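# Morse theory for Vietoris–Rips complexes: generic submanifolds and round spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a handle attachment theorem, valid at all scales, for the Vietoris–Rips filtration of a generic closed submanifold of Euclidean space. It implies that generic barcodes are finite in every degree. For round spheres we prove the Adamaszek–Adams–Frick conjecture on the second homotopy type in every dimension, and find the exact scale of the next transition. We also show that for $n\ge2$ the filtration of $S^n$ has infinitely many transitions below $\arccos(-1/n)$.

## 1. Introduction

For a metric space $A$, let $\mathrm{VR}(A;r)$ be the simplicial complex of finite subsets of diameter less than $r$. For a closed Riemannian manifold and small $r$, it has the homotopy type of the manifold [H]. Adams, Bush and Virk [ABV, §2] pose the problem of finding a Morse theory that describes the larger scales.

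### Previous results

Mémoli and Wang [MW] proved the first half of such a theory: the homotopy type is constant on intervals containing no stationary value of the diameter function. They deduce that real-analytic Riemannian manifolds have finite barcodes in each degree. For smooth metrics they show that the stationary values have Hausdorff dimension zero. Their theorem does not say which stationary values are transitions, or what is attached there. Goričan and Virk [GV] describe deaths in $H_0$ and births in $H_1$. Zaremsky [Z] gives descending-link criteria for the absence of transitions.

For the unit sphere with its geodesic metric, put
$$c_j=\arccos\Big(\frac{-1}{\,n-1+\sec\frac{\pi}{2j+1}}\Big)\qquad(j\ge1).$$
Thus $c_1=\arccos\frac{-1}{n+1}$, $c_2=\arccos\frac{-1}{n-2+\sqrt5}$, and $c_j\uparrow\arccos\frac{-1}{n}$.

It is known that $\mathrm{VR}(S^n;r)\simeq S^n$ for $r\le c_1$ [LMO]. The next homotopy type was known for $n=1$, where all scales are understood [AA], and for $n=2$ [K2, LMO].

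Adamaszek, Adams and Frick [AAF] showed that the closed metric thickening at the single scale $c_1$ is homotopy equivalent to the join $S^n*\big(SO(n+1)/A_{n+2}\big)$. They conjectured that this is the homotopy type just above $c_1$. Lim, Mémoli and Wang [LMW] recently constructed odd maps in both directions between this join and the thickenings on an unspecified short interval. The stationary values are locally finite below $\arccos(-1/n)$ and include every $c_j$ [MW].

### New results

Let $M\subset\mathbb R^D$ be a closed smooth submanifold of dimension $m\ge1$, with the Euclidean distance. Write $V_r=\mathrm{VR}(M;r)$.

Let $X\subset M$ have $k$ points and diameter $c>0$. A pair at distance $c$ is *tight*. A *stress* is a system of symmetric weights $\omega_{xy}\ge0$ on the tight pairs such that each force
$$\nu_x=\sum_y\omega_{xy}(x-y)$$
is normal to $M$ at $x$.

- $X$ is *stationary* if it has a stress in which every point meets a positive weight.
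- The *lens* of $X$ is $L_X=\{y\in M:|y-x|<c\text{ for all }x\in X\}$.
- $X$ is *critical* if it is stationary and $X\cap\overline{L_X}=\emptyset$.

Regard a stationary set as a point $x\in M^k$. It is *nondegenerate of index $\lambda$* if there is a submanifold $\Sigma\ni x$ with three properties: the tight pairs have equal lengths along $\Sigma$; every vector outside $T_x\Sigma$ lengthens some tight pair to first order; and $\operatorname{diam}|_\Sigma$ has a nondegenerate critical point of index $\lambda$ at $x$.

**Theorem A.** For a residual set of $C^\infty$ embeddings of $M$ in $\mathbb R^D$, the following hold.

1. For each $k$ there are finitely many stationary sets with $k$ points. All stationary sets are nondegenerate, and distinct ones have distinct diameters.
2. If $0<a<b$ and $[a,b)$ contains no diameter of a *critical* set with at most $q+1$ points, then $V_a\to V_b$ is $q$-connected.
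3. If $X$ is critical, with $k$ points, diameter $c$ and index $\lambda$, there is a map
$$\varphi:S^{k+\lambda-2}*\mathrm{VR}(L_X;c)\longrightarrow V_c$$
such that $V_c\to V_b$ extends to the mapping cone of $\varphi$ for every $b>c$. The extension is $q$-connected whenever $(c,b)$ contains no diameter of a critical set with at most $q+1$ points.

In particular, a critical set with empty lens attaches one cell of dimension $k-1+\lambda$.

**Corollary B.** For each $q$ there is an open dense set of embeddings for which every $H_q(V_r;\mathbb Z)$ is finitely generated and the degree-$q$ barcode is finite over every field.

For the embeddings of Theorem A, every finite positive endpoint of a bar is the diameter $c$ of a critical set $X$, and
$$\#\{\text{births at }c\text{ in degree }q\}+\#\{\text{deaths at }c\text{ in degree }q-1\}=\dim\tilde H_{q-k-\lambda}\big(\mathrm{VR}(L_X;c)\big).$$
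Here $\tilde H_{-1}(\emptyset)$ has dimension one.

**Theorem C.** Let $n\ge1$.

1. For $c_1<r\le c_2$,
$$\mathrm{VR}(S^n;r)\simeq S^n*\big(SO(n+1)/A_{n+2}\big),$$
and the inclusions within this range are homotopy equivalences.
2. For every $j\ge1$ and all $b>c_j$ sufficiently close to $c_j$,
$$H_{2j+n-1}\big(\mathrm{VR}(S^n;b),\mathrm{VR}(S^n;c_j);\mathbb Z/2\big)\neq0.$$

Part 1 proves the conjecture of [AAF], and part 2 shows that $c_2$ is exactly the next transition.

Conjecture 1.4 of [ABV] predicts that an increasing sequence of scales divides $(0,\pi)$ into intervals on which all inclusions are equivalences. Part 2 disproves this for $n\ge2$, since the $c_j$ accumulate below $\pi$. We do not decide the weaker conjecture that only countably many homotopy types occur. Nor do we treat generic intrinsic Riemannian distances.

### Method

Arnal, Cohen-Steiner and Divol [ACD] prove a Morse theorem for the offsets of a generic submanifold. They express criticality and its degeneracies as semialgebraic multijet conditions, exclude the degeneracies by codimension, and obtain handles from a nonsmooth normal form. We apply this idea to the diameter function.

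Two new phenomena must be handled. A vertex can split into a cluster of nearby vertices, and a stationary simplex enters the filtration together with all its cofaces. Theorem C is a Morse–Bott version of the argument, combined with a sharp geometric inequality (Proposition 12).

## 2. Spaces of tuples

In the proofs we measure scale by $h(x,y)=\frac12|x-y|^2$, which only reparametrizes the filtration. "Equivalence" means weak homotopy equivalence. If $y,z$ are tight neighbours of $x$, then $|y-z|\le|x-y|=|x-z|$, so
$$\langle x-y,x-z\rangle>0.\tag{1}$$
In particular, the force at a point meeting a positive weight is nonzero.

A *system* $Y$ is a semi-simplicial space. Usually $Y_p\subset M^{p+1}$ and the face maps delete entries. Its realization is $\|Y\|$. We use three standard facts.

- **(R1)** Realization preserves levelwise equivalences and homotopy pushouts. A map that is an equivalence in levels $p\le q$ realizes to a $q$-connected map [ER].
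- **(R2)** If $(v)\in Y_0$ and prepending $v$ preserves $Y$, then $\|Y\|$ is contractible [ER].
- **(R3)** Suppose $Y$ is covered by levelwise open subsystems. If $Y'\to Y$ realizes to an equivalence over each finite intersection of them, it realizes to an equivalence. Indeed, each level is the homotopy colimit of the Čech nerve of its cover [DI], and homotopy colimits commute.

**Lemma 1.** Let $\mathcal C$ be a simplicial complex whose vertex set is a space $A$. Suppose every simplex lies in an open set $U$ all of whose finite subsets are simplices. Let $Y_p\subset A^{p+1}$ consist of the tuples spanning simplices. Then $\|Y\|\simeq|\mathcal C|$, naturally under inclusions.

*Proof.* Let $Y^\delta$ be $Y$ with the discrete topology. The standard map $\|Y^\delta\|\to|\mathcal C|$ is an equivalence. Cover $Y$ by the systems $(U^{p+1})_p$. Every nonempty finite intersection has contractible realization in both topologies, by (R2). Apply (R3) to $Y^\delta\to Y$. ∎

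We call $Y$ the *model* of $\mathcal C$.

On $M^{p+1}$, let $h_e(y)=h(y_a,y_b)$ for $e=\{a,b\}$, and let $F=\max_e h_e$, with $F=0$ if $p=0$. A pair is *active* if $h_e=F$. The sublevel sets of $F$ form systems $Y^{<r}$ and $Y^{\le r}$, and $\|Y^{<r}\|\simeq V_r$.

Call a tuple *singular* if $F>0$ and $0$ lies in the convex hull of the active differentials $dh_e$. Adding weights over repeated entries shows that this happens exactly when its entries contain a stationary set of the same diameter.

For a given level $c>0$, let $K_p$ be the closed set of singular tuples with $F=c$. Then $Y^-=Y^{\le c}\setminus K$ is a system.

**Lemma 2.** Fix $p$.

- (a) If $F$ has no singular value in $[a,b)$, where $a>0$, then $Y_p^{<a}\to Y_p^{<b}$ is an equivalence.
- (b) $Y_p^{<c}\to Y_p^-$ is an equivalence.
- (c) If $c\ge0$, $F$ has no singular value in $(c,b)$, and $Y_p^{\le c}$ is an absolute neighbourhood retract (ANR), then $Y_p^{\le c}\to Y_p^{<b}$ is an equivalence.

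*Proof.* Near a nonsingular tuple with $F>0$, separation gives a vector field that decreases every active $h_e$. Cut these fields off and sum countably many of them with small positive coefficients. The resulting smooth flow never increases $F$. It decreases $F$ at a uniform rate on compact sets of nonsingular tuples with $F>0$.

This proves (b). It proves (a) by pushing compact families down. For (c), it pushes any compact family into an arbitrarily small neighbourhood of $Y_p^{\le c}$, while preserving that set. A small neighbourhood deforms into this compact ANR within $Y_p^{<b}$, fixing it pointwise. ∎

The use of tuple spaces, and part (a), follow [MW].

## 3. Generic embeddings

### 3.1. Finiteness

Ordinary multijet transversality does not control colliding points. We use the interpolation idea of Grigoriev and Yakovenko [GY]. For the standard facts on semialgebraic sets and stratifications, see [BCR, GM].

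Let $\mathcal A\subset(\mathbb R^D\times\mathrm{Gr}_m(\mathbb R^D))^s$ be semialgebraic. For an embedding $f$, put
$$\mathcal A_f=\{x\in M^s:(f(x_i),df(T_{x_i}M))_i\in\mathcal A\}.$$
Repeated entries are allowed.

**Lemma 3.** For an open dense set of $f$, the set $\mathcal A_f$ is a finite union of connected strata of a Whitney stratification of $M^s$.

*Proof.* By the Nash–Tognoli theorem, realize the abstract manifold $M$ as a compact nonsingular algebraic set in some $\mathbb R^d$. Let $\Pi$ be the space of polynomial maps $\mathbb R^d\to\mathbb R^D$ of degree less than $2s$ in each variable.

For $g\in C^\infty(\mathbb R^d,\mathbb R^D)$ and $x\in M^s$, define $I_xg\in\Pi$ by Hermite interpolation in each variable in turn. The nodes are the corresponding coordinates of $x_1,\dots,x_s$, each listed twice. Then $I_xg$ has the same 1-jet as $g$ at every $x_i$, and $I_x$ is the identity on $\Pi$. The integral formula for divided differences shows that
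$$\Phi_g:M^s\to M^s\times\Pi,\qquad x\mapsto(x,I_xg)$$
is smooth, including on the diagonals, and depends continuously on $g$.

Let $\mathcal B$ be the set of $(x,P)$ such that $P|_M$ is immersive at each $x_i$ and its values and tangent planes there lie in $\mathcal A$. This set is semialgebraic, and $\mathcal A_{g|_M}=\Phi_g^{-1}(\mathcal B)$. Choose a finite Whitney stratification of $M^s\times\Pi$ compatible with $\mathcal B$.

The map $(x,P)\mapsto\Phi_{g+P}(x)=(x,I_xg+P)$ is a diffeomorphism. By Sard's theorem, $\Phi_{g+P}$ is transverse to all strata for almost every $P$. Transversality to a Whitney stratification is an open condition, since $M^s$ is compact. The pulled-back stratification is Whitney, and by compactness its strata have finitely many components.

Finally, restriction $g\mapsto g|_M$ is a continuous open surjection, because it has a continuous linear section. ∎

**Proposition 4.** For each $p$ and an open dense set of embeddings, $F$ has finitely many singular values on $M^{p+1}$. For a residual set of embeddings, $Y_p^{\le c}$ is an ANR for every $p$ and every stationary diameter $c$.

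*Proof.* Apply Lemma 3 to the singular tuples with a prescribed set of active pairs. On a stratum, all active $h_e$ equal $F$. For a tangent vector $w$ and balancing convex weights $\omega$, we get $dF(w)=\sum\omega_e\,dh_e(w)=0$. So $F$ is constant on each of finitely many connected strata.

Next apply Lemma 3, for all $k$ and $p$, to
$$\{(x,y)\in M^k\times M^{p+1}:x\text{ is singular and }F(y)\le F(x)\}.$$
This set is compact by the first part. Being Whitney stratified, it is triangulable [Go]. Its open and closed subset $K_{k-1}\times Y_p^{\le c}$ is therefore an ANR. If $k$ is chosen with $K_{k-1}\ne\emptyset$, then $Y_p^{\le c}$ is a retract of it. ∎

### 3.2. Nondegeneracy

Let $X=\{x_1,\dots,x_k\}$ be stationary. Call $x_i$ *firm* if the following holds. Let $\alpha\ge0$ be any nonzero weights on its tight neighbours such that $\sum_j\alpha_jh(\cdot,x_j)$ has a critical point at $x_i$. Then the Hessian of this function is positive definite on
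$$\{w\in T_{x_i}M:\ w\perp x_i-x_j\text{ whenever }\alpha_j>0\}.$$
This is the strong second-order condition of nonlinear programming [Ko].

**Proposition 5.** For a residual set of embeddings, every stationary set $X$, of diameter $c$, satisfies the following.

- **(G1)** There is no nonempty finite $R\subset M\setminus X$, with weights on the pairs of $X\cup R$ at which $h=c$, such that the force at every point of $R$ is nonzero and normal to $M$.
- **(G2)** $X$ is nondegenerate.
- **(G3)** Each point of $X$ is firm or lies in $\overline{L_X}$.

By (G1), $X$ is the only stationary set of diameter $c$. Indeed, given two, label them so that $X'\not\subset X$ and take $R=X'\setminus X$.

*Proof.* Let $\mathcal J$ be the manifold of triples $(x,T,\mathrm{II})$, where $x\in\mathbb R^D$, $T$ is an $m$-plane, and $\mathrm{II}:\mathrm{Sym}^2T\to T^\perp$ is linear. Position, tangent plane and second fundamental form define a submersion from 2-jets of immersions to $\mathcal J$. By multijet transversality [GG], a generic embedding avoids, at all $k$-tuples of distinct points, any given semialgebraic subset of $\mathcal J^k$ of codimension greater than $km$.

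**The basic count.** For a tuple $x\in(\mathbb R^D)^k$ of distinct points, let $\partial F(x)$ be the convex hull of the active ambient gradients. For a set $A$ of tight neighbours of $x_i$, let
$$W_{i,A}=\operatorname{span}\{x_i-x_j:j\in A\}.$$
Write $W_i$ when $A$ contains all of them. Partition the tuples into finitely many semialgebraic submanifolds $S$ on which the active pairs and all $\dim W_i$ are constant.

Differences of active gradients are normal to $S$, so $\dim\partial F(x)\le\operatorname{codim}S$. Hence
$$G=\{(x,\nu):\nu\in\partial F(x),\ \nu_i\ne0\text{ for all }i\}$$
has dimension at most $kD$. Each condition $T_i\perp\nu_i$ has codimension $m$. Therefore
$$\tilde G=\{(x,\nu,T,\mathrm{II}):(x,\nu)\in G,\ T_i\perp\nu_i\text{ for all }i\}$$
has dimension at most $\dim\mathcal J^k-km$. Every stationary set gives a point of $\tilde G$. Generically, these points avoid any given semialgebraic subset of dimension less than $\dim\mathcal J^k-km$.

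**Proof of (G1).** Fix $l=|R|$, the graph of weighted pairs meeting $R$, and a point of $\tilde G$. Stratify the set of positions $y\in(\mathbb R^D)^l$ at which all these pairs have $h=F(x)$. The vector $\nu'$ of forces on $R$ is normal to the stratum through $y$. So the pairs $(y,\mathbb R\nu')$ form a set of dimension at most $lD-1$. Normality of the $l$ nonzero forces imposes $lm$ further conditions on the tangent planes. The forbidden subset of $\mathcal J^{k+l}$ thus has codimension at least $(k+l)m+1$.

**Four generic conditions.** Let $\omega$ be the convex weights of least norm representing $\nu$. On $\prod T_i$ define
$$Q(w)=\sum_{i<j}\omega_{ij}|w_i-w_j|^2+\sum_i\langle\nu_i,\mathrm{II}_i(w_i,w_i)\rangle.$$
This is the Hessian of $\sum\omega_eh_e$ on $M^k$. Let $Q_i$ be its restriction to $Z_i=T_i\cap W_i^\perp$ in the $i$th factor. We may assume:

- (a) $\dim\partial F(x)=\operatorname{codim}S$, and $\nu$ lies in the relative interior of $\partial F(x)$.
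- (b) If $\nu_i\in W_{i,A}$, then $W_{i,A}=W_i$.
- (c) Each orthogonal projection $W_{i,A}\to T_i$ is onto or has kernel contained in $\mathbb R\nu_i$.
- (d) $Q$ is nondegenerate on $T_xS\cap\prod T_i$, and every $Q_i$ is nondegenerate.

Indeed, (a) fails on a subset of $G$ of dimension less than $kD$ (compare [DIL]). So does (b), because the $i$th projection of $\partial F(x)$ spans $W_i$.

For (c), fix $(x,\nu)$ and first project $W_{i,A}$ to $\nu_i^\perp$. The image projects with maximal rank to a generic $m$-plane of $\nu_i^\perp$.

For (d), fix $(x,\nu,T)$. The determinants are polynomials in $\mathrm{II}$. They are nonzero because the choice $\langle\nu_i,\mathrm{II}_i(w,w)\rangle=|w|^2$ makes $Q$ positive definite.

By multijet transversality we may also assume that $M^k$ is transverse to every $S$.

**Proof of (G2).** Take $\Sigma=S\cap M^k$. If $w\in\prod T_i$ is not tangent to $\Sigma$, its component $w'$ normal to $S$ is nonzero. By (a), $\nu+\varepsilon w'\in\partial F(x)$ for small $\varepsilon>0$. Since $\langle\nu+\varepsilon w',w\rangle=\varepsilon|w'|^2>0$, some active $dh_e(w)$ is positive. On $\Sigma$ we have $F=\sum\omega_eh_e$, whose Hessian is nondegenerate by (d).

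**Proof of (G3).** We first claim that if $W_i\ne\mathbb R^D$, then every relation $\sum\beta_j(x_i-x_j)=0$ among tight neighbours has $\sum\beta_j=0$.

Take $0\ne w\perp W_i$. Moving only $x_i$, with velocity $w$, is orthogonal to all active gradients. By (a), this is the velocity of a curve in $S$. Since $\dim W_i$ is constant on $S$, the relation extends smoothly along the curve. Differentiating gives $(\sum\beta_j)w\in W_i$, which proves the claim.

Now let $\alpha$ be weights as in the definition of firmness, with support $A$. If $W_{i,A}\to T_i$ is onto, the subspace in that definition is zero. Otherwise (c) and (1) give
$$\sum_j\alpha_j(x_i-x_j)=\theta\nu_i\quad\text{with }\theta>0.$$
Then $W_{i,A}=W_i\neq\mathbb R^D$ by (b), and $\sum_j\alpha_j=\theta\sum_j\omega_{ij}$ by the claim. So the subspace is $Z_i$, and the Hessian on it is $\theta Q_i$. Thus $x_i$ is firm if $Z_i=0$ or $Q_i$ is positive definite.

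In the remaining case, (d) gives $w\in Z_i$ with $Q_i(w)<0$. No $W_{i,A}$ projects onto $T_i$, so the Hessian is negative on $w$ for every such $\alpha$. Work in a chart centred at $x_i$, and put $g_j=h(\cdot,x_j)$. The theorem of the alternative for strict linear inequalities gives $z$ with
$$dg_j(z)+\tfrac12d^2g_j(w,w)<0$$
for all tight neighbours $x_j$. Since $dg_j(w)=0$, the point $sw+s^2z$ lies in $L_X$ for small $s\ne0$. ∎

## 4. Crossing a stationary diameter

Fix an embedding satisfying Propositions 4 and 5 for all $p$. Fix a stationary set $X$ of diameter $c$, and write $L=L_X$. Note that $L\cap X=\emptyset$.

Now $K$ consists of the tuples in $Y^{\le c}$ that contain $X$. Let $K^\circ\subset K$ consist of those whose entries outside $X$ lie in $L$ and have pairwise $h<c$. Put $\hat Y_p=Y_p^{<c}\cup K_p^\circ$.

**Lemma 6.** If $\hat Y_p\subset B\subset Y_p^{\le c}$, both inclusions are equivalences.

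*Proof.* Call a pair $e$ *exceptional at $y$* if $y\in K$ and both of its entries lie in $X$. For each $y$ with $F(y)=c$, we construct a vector field $\xi_y$ supported near $y$ such that:

- $dh_e(\xi_y)\le0$ wherever $h_e\ge c$, for every $e$;
- the inequality is strict at $y$ for each active nonexceptional $e$.

If $y\notin K$, use separation. If $y\in K$, let the field vanish identically in the coordinates where $y_a\in X$. The other entries have a velocity that decreases all active pairs involving them. Otherwise, separation would give nonzero nonnegative weights on those pairs, balanced at all these entries. Let $R$ be the set of such entries meeting a positive weight. Their forces are nonzero by (1), contradicting (G1).

Sum countably many of these fields with small positive coefficients, so that strictness holds at every active nonexceptional pair on $\{F=c\}$. The flow $\psi_s$ preserves each set $\{h_e\le c\}$ for $s\ge0$.

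Let $y\in Y_p^{\le c}$ and $s>0$. If $h_e(\psi_sy)=c$, the derivative of $h_e$ there cannot be negative, so $e$ is exceptional at $\psi_sy$. Hence $\psi_s(Y_p^{\le c})\subset\hat Y_p$ for all $s>0$. The lemma follows. ∎

### 4.1. Noncritical sets change nothing

**Proposition 7.** If $X$ is not critical, then $\|Y^{<c}\|\to\|Y^{\le c}\|$ is an equivalence.

*Proof.* Say $x_1\in\overline L$. Let $\Lambda$ be the intersection of $L$ with a neighbourhood of $x_1$ of diameter less than $c$. For $v\in\Lambda$, let $Y^v$ be the open subsystem of $Y^{\le c}$ consisting of tuples all of whose entries satisfy $h(\cdot,v)<c$.

Each tuple of $K^\circ$ lies in $Y^v$ for $v\in\Lambda$ close enough to $x_1$. Its entries in $X$ qualify because $v\in L$, and its entries in $L$ qualify by continuity. By Lemma 6, the system $B=Y^-\cup\bigcup_vY^v$ is levelwise equivalent to $Y^{\le c}$.

Apply (R3) to $Y^-\to B$ with this cover. Over an intersection involving $Y^-$, the map is the identity. Over $Y^{v_0}\cap\dots\cap Y^{v_l}$, both source and target are preserved by prepending $v_0$, since $v_0\notin X$. Both have contractible realizations by (R2). Lemma 2(b) finishes the proof. ∎

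### 4.2. Two local lemmas

The first lemma merges a cluster to one point.

**Lemma 8.** Let $x_i$ be firm, and let the tuple $\tau^0$ list its tight neighbours, each at least once. Put $\phi_\tau(y)=\max_ah(y,\tau_a)$. On a neighbourhood of $(x_i,\tau^0)$ there is a homotopy $\Gamma_s(y,\tau)\in M$ such that
$$\Gamma_0(y,\tau)=y,\qquad\phi_\tau(\Gamma_s(y,\tau))\le\phi_\tau(y),\qquad\Gamma_s(x_i,\tau^0)=x_i,$$
and $\Gamma_1(y,\tau)$ is independent of $y$.

*Proof.* Call $(y,\tau)$ *balanced* if some convex combination $g=\sum\alpha_ah(\cdot,\tau_a)$ of the active functions has a critical point at $y$. The stress shows that $(x_i,\tau^0)$ is balanced.

For balanced pairs near $(x_i,\tau^0)$, the Hessian of $g$ is positive definite on the common kernel of the differentials with $\alpha_a>0$. Otherwise, take a limit of offending weights and unit vectors. The support of the weights can only shrink in the limit, so this contradicts firmness.

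It follows that such a $y$ is a strict local minimum of $\phi_\tau$. Indeed, suppose $y_l\to y$ with $y_l\ne y$ and $\phi_\tau(y_l)\le\phi_\tau(y)$, and let $w$ be a limiting direction. All active differentials are nonpositive on $w$, so those with $\alpha_a>0$ vanish on $w$. Then $g(y_l)\le g(y)$ contradicts positivity of the Hessian.

As in Lemma 2, choose a flow that fixes $\tau$, fixes the balanced pairs, and strictly decreases $\phi_\tau$ elsewhere. It has the following trapping property. If $z$ is a strict local minimum of $\phi_\tau$ and $B$ is a small ball around $z$, then all trajectories starting near $(z,\tau)$ remain in $B$. This holds because their initial values are below the minimum on $\partial B$.

Hence trajectories from a small neighbourhood $U\times\mathcal T$ of $(x_i,\tau^0)$, with $U$ connected, stay near $x_i$. Each has a limit point, which is balanced and so a strict local minimum. By trapping, the trajectory converges to that point, and the flow extends continuously to time $\infty$.

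For fixed $\tau$, the limit map sends the connected set $U$ into the set of strict local minima of $\phi_\tau$. That set is countable, so the limit map is constant. Reparametrize $[0,\infty]$ as $[0,1]$. ∎

**Lemma 9.** Let $Z\subset A\subset B$ be metrizable spaces, with $Z$ closed in $B$. Suppose that an open neighbourhood $N$ of $Z$ has a homotopy $H_s:N\to B$, starting at the inclusion, such that
$$H_1(N)\subset A,\qquad H_s(N\cap A)\subset A,\qquad H_s(N\setminus Z)\subset B\setminus Z.$$
Then $B$ is the homotopy pushout of $A\leftarrow A\setminus Z\to B\setminus Z$.

*Proof.* The homotopy pushout is modelled by
$$C_A=(B\setminus Z)\times\{0\}\ \cup\ (A\setminus Z)\times[0,1]\ \cup\ A\times\{1\}\ \subset B\times[0,1].$$
The corresponding space $C_B$ deformation retracts to $B\times\{1\}$. Choose $\alpha,\beta:B\to[0,1]$ supported in $N$, with $\beta=1$ on $Z$ and $\alpha=1$ wherever $\beta>0$. The homotopy
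$$(z,u)\mapsto\big(H_{s\alpha(z)}(z),\,(1-s+s\beta(z))u\big)$$
deforms $C_B$ into $C_A$ and preserves $C_A$. ∎

### 4.3. Critical sets attach a cone

**Proposition 10.** If $X$ is critical of index $\lambda$, then $\|Y^{\le c}\|$ is equivalent, under $\|Y^{<c}\|$, to the mapping cone of a map $S^{k+\lambda-2}*\mathrm{VR}(L;c)\to\|Y^{<c}\|$.

*Proof.* All $x_i$ are firm by (G3). Choose disjoint open sets $U_i\ni x_i$ missing $L$. Take them small enough that $h<c$ on $U_i\times U_j$ whenever $x_i,x_j$ are not tight, including when $i=j$.

**Step 1: the normal form.** By (G2) and the Morse lemma, there are coordinates $(t,t',z)$ near $x\in M^k$, with $t\in\mathbb R^\lambda$, such that
$$\Sigma=\{z=0\},\qquad F(t,t',0)=c-|t|^2+|t'|^2.$$
For tight $e$, put $\ell_e=\partial_zh_e(0)$. Then $\max_e\ell_e(z)\ge\kappa|z|$ for some $\kappa>0$. Shrink the chart so that $\|\partial_zh_e-\ell_e\|<\kappa/4$ throughout.

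The tight $h_e$ agree on $\Sigma$. So if $e$ is active at $(t,t',sz)$, with $0<s\le1$, then $\ell_e(z)\ge\kappa|z|/2$. Thus $h_e$ increases along that ray, and $F(t,t',sz)\le F(t,t',z)$.

Shrinking first $z$ and then $t'$ is therefore an $F$-nonincreasing deformation onto the disc $x(t)=(t,0,0)$, fixing the disc. Choose $\varepsilon>0$ so that $x(t)\in\prod U_i$ for $|t|<\varepsilon$.

**Step 2: the handle.** Let $\Delta^X$ be the simplex on $X$. Let $J$ and $J^\partial$ be the models of $\Delta^X*\mathrm{VR}(L;c)$ and $\partial\Delta^X*\mathrm{VR}(L;c)$. Then $J_p$ is the topological disjoint union of $J_p^\partial$ and $K_p^\circ$.

Choose a continuous $\rho:X\sqcup L\to(0,\varepsilon]$ such that $h(v,x_i(t))<c$ for all $i$ whenever $v\in L$ and $|t|<\rho(v)$. Define systems
$$E_p=\{(t,y)\in\mathbb R^\lambda\times J_p:|t|<\min_a\rho(y_a)\},\qquad E_p^-=E_p\setminus(\{0\}\times K_p^\circ).$$
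Replacing each entry $x_i$ by $x_i(t)$ gives a square of systems
$$\begin{matrix}E^-&\longrightarrow&Y^-\\ \downarrow&&\downarrow\\ E&\longrightarrow&Y^{\le c}.\end{matrix}\tag{2}$$

**Step 3: the square is a levelwise homotopy pushout.** Let $O$ be the open set of tuples that have all entries in $L\cup\bigcup U_i$, meet every $U_i$, and have $h<c$ on every pair with an entry in $L$. The entries in $U_i$ form the $i$th *cluster*.

Let $A_1\subset O\cap\hat Y_p$ consist of the tuples in which the entries of each cluster coincide. Let $A_2$ be the homeomorphic image of the part of $E_p$ over $K_p^\circ$. Then
$$K_p^\circ\subset A_2\subset A_1\subset\hat Y_p.$$

Near $K_p^\circ$, merge the clusters one after another. To merge the $i$th, apply Lemma 8 to all its entries, with $\tau$ the entries of the clusters at its tight neighbours. Keep the entries in $L$ fixed.

This homotopy fixes $K_p^\circ$, keeps merged clusters merged, and does not increase the diameter of the union of the clusters. By compactness of $[0,1]$, it stays in $O$ on a neighbourhood of $K_p^\circ$. So Lemma 9 applies to $K_p^\circ\subset A_1\subset\hat Y_p$. In the same way, the deformation of Step 1 lets us apply it to $K_p^\circ\subset A_2\subset A_1$.

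Pasting the two squares, $\hat Y_p$ is the homotopy pushout of $A_2\leftarrow A_2\setminus K_p^\circ\to Y_p^{<c}$. By Lemmas 2(b) and 6, we may replace $Y_p^{<c}$ and $\hat Y_p$ by $Y_p^-$ and $Y_p^{\le c}$. The part of $E_p$ over $J_p^\partial$ is an open and closed summand of both $E_p^-$ and $E_p$, so it does not affect the pushout.

**Step 4: realization.** Radial shrinking shows that $E\subset\mathbb R^\lambda\times J$ is a levelwise equivalence, so $\|E\|$ is contractible. It also shows that $E^-$ is levelwise equivalent to the open union
$$\big((\mathbb R^\lambda\setminus0)\times J\big)\ \cup\ \big(\mathbb R^\lambda\times J^\partial\big).$$
Since $\|J\|$ is contractible, Lemma 1 gives
$$\|E^-\|\simeq S^{\lambda-1}*\|J^\partial\|\simeq S^{\lambda-1}*S^{k-2}*\mathrm{VR}(L;c).$$
Realizing (2) proves the proposition. ∎

### 4.4. Proofs of Theorem A and Corollary B

Part 1 of Theorem A follows from Propositions 4 and 5.

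For part 2, list the diameters $r_1<\dots<r_l$ in $[a,b)$ of stationary sets with at most $q+1$ points. None of these sets is critical. Consider
$$\|Y^{<a}\|\to\|Y^{<r_1}\|\to\|Y^{\le r_1}\|\to\|Y^{<r_2}\|\to\dots\to\|Y^{\le r_l}\|\to\|Y^{<b}\|.$$
The maps $\|Y^{<r_i}\|\to\|Y^{\le r_i}\|$ are equivalences by Proposition 7. The others are $q$-connected by Lemma 2, Proposition 4 and (R1). For part 3, start the same chain at $\|Y^{\le c}\|$ and use Proposition 10. ∎

For Corollary B, apply the open dense statement of Proposition 4 for $p\le q+1$. By Lemma 2(a) and (R1), $H_q(V_a)\to H_q(V_b)$ is an isomorphism whenever $[a,b)$ misses a fixed finite set. For $a<b$, the inclusion $V_a\to V_b$ factors up to homotopy through a finite complex, by moving vertices to a sufficiently fine finite net. This proves both finiteness statements.

For the formula, take $b$ slightly larger than $c$. By Theorem A,
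$$H_q(V_b,V_c)\cong\tilde H_{q-1}\big(S^{k+\lambda-2}*\mathrm{VR}(L;c)\big)\cong\tilde H_{q-k-\lambda}\big(\mathrm{VR}(L;c)\big).$$
The exact sequence of the pair identifies the dimension of the left side with the number of births and deaths. Theorem A(2) excludes other endpoints. ∎

## 5. Round spheres

Now let $M=S^n$, so that $h=1-\langle x,y\rangle$. We also write $c_j$ for the corresponding value of $h$.

Every $Y_p^{\le c}$ is compact and semialgebraic, hence an ANR. The singular tuples form a semialgebraic set, so the argument of Proposition 4 gives finitely many singular values for each $p$.

If tight pairs have inner product $-t$, the stress equations read
$$\sum_y\omega_{xy}\,y=-t\,d_x\,x,\qquad d_x=\sum_y\omega_{xy}.\tag{3}$$
Summing over $x$ gives $(1+t)\sum d_xx=0$. Thus every stationary set has $\sum d_xx=0$, and hence $t>0$.

### 5.1. Pyramids

We use the pyramids of Lovász and Katz [Lo, K1]. Their stationarity in all dimensions is proved in [MW].

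Given $X\subset S^{l-1}$ with least inner product $-t$, put $t'=t/(1+t)$. Its *pyramid* is
$$\{(\sqrt{1-t'^2}\,x,-t'):x\in X\}\cup\{(0,1)\}\subset S^l.$$
The least inner product is now $-t'$. The tight pairs are the old ones together with all pairs containing the new apex.

Let $X_j\subset S^n$ be the $(n-1)$-fold pyramid over the regular $(2j+1)$-gon. It has $k=2j+n$ points. Since $1/t'=1/t+1$, its diameter is $c_j$. The set $X_1$ is the regular simplex.

**Lemma 11.**

- (a) Adding any new point to $X_j$ increases its diameter.
- (b) Every $k$-tuple near an enumeration of $X_j$ with $F\le c_j$ is a rotated copy of it.
- (c) $X_j$ is stationary, and no proper subset of the same diameter is stationary.

*Proof.* Let $-t$ be the least inner product in $X_j$. Every facet of $\operatorname{conv}X_j$ lies in a hyperplane $\langle\cdot,x\rangle=-t$ with $x\in X_j$. This holds for the polygon and is inherited by pyramids. So a point having inner product at least $-t$ with all of $X_j$ lies in $\operatorname{conv}X_j$. This polytope meets the sphere only in $X_j$, which proves (a).

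There is a stress that is positive on all tight pairs. For the polygon, use equal weights. Given such a stress on a base with least inner product $-t$, give the pair joining $x$ to the apex the weight $t\,d_x$. Equation (3) for the pyramid follows from $\sum d_xx=0$ and $t-t'=tt'$.

Next suppose a tangent velocity $w$ has $dh_e(w)=0$ for all tight $e$. The $n-1$ apexes are linearly independent and pairwise tight. After subtracting an infinitesimal rotation, they are therefore at rest. Each polygon vertex then moves along the polygon's circle. The tight diagonals form a connected cycle and force equal angular velocities. So $w$ is an infinitesimal rotation.

If (b) failed, measure displacements of offending tuples from their nearest points on the rotation orbit. A limiting direction would be a unit vector $w$ normal to the orbit, with $dh_e(w)\le0$ for every tight $e$. The positive stress forces equality for every $e$, a contradiction.

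Finally, the tight differentials have rank $kn-\binom{n+1}2$. Their number is $(2j+1)n+\binom{n-1}2$, which is exactly one more. So the positive stress spans their linear relations. This proves (c). ∎

**Proof of Theorem C(2).** Put $c=c_j$. By Lemma 2 and (R1), for $b$ slightly larger than $c$ the group in question is $H_{k-1}(\|Y^{\le c}\|,\|Y^-\|;\mathbb Z/2)$.

Define $\theta:Y_{k-1}^{\le c}\to\mathbb Z/2$ to be $1$ exactly on the enumerations of congruent copies of $X_j$. It is locally constant by Lemma 11(b).

Suppose a face of $y\in Y_k^{\le c}$ has $\theta=1$. By Lemma 11(a), $y$ lists a copy of $X_j$ with one repetition. So exactly two of its faces have $\theta=1$. Thus $\theta$ is a cocycle on the semi-simplicial set $\pi_0Y^{\le c}$. It vanishes on $Y^-$, and so defines a relative cohomology class.

By Lemma 11(c), the simplex given by one enumeration of $X_j$ has its boundary in $\|Y^-\|$. It is a relative cycle on which $\theta$ equals $1$. ∎

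### 5.2. The sharp gap

**Proposition 12.** Every stationary subset of $S^n$ of diameter less than $c_2$ is a regular simplex with $n+2$ vertices.

*Proof.* First consider any finite set $X\subset S^n$ with all inner products at least $-t$, where $t>0$. In $\mathbb R^{n+2}$ put
$$u_x=\frac{(x,\sqrt t)}{\sqrt{1+t}},\qquad v=\big(0,\sqrt{1+1/t}\big),\qquad\delta=n+1-\frac1t.$$
This is Lovász's "umbrella" normalization. The $u_x$ are unit vectors with $g_{xy}:=\langle u_x,u_y\rangle\ge0$. Also $\langle v,u_x\rangle=1$ and $|v|^2=n+2-\delta$. So any representation $v=\sum a_xu_x$ with all $a_x\ge0$ satisfies
$$1-a_x=\sum_{y\ne x}g_{xy}a_y\ge0,\qquad\sum_xa_x=n+2-\delta.\tag{4}$$

Call a subset a *frame* if its vectors $u_x$ are independent and $v$ is a positive combination of them. Assume $\delta<1$. By (4), every frame has exactly $n+2$ elements, and $\delta=\sum(1-a_x)\ge0$, summed over the frame. Moreover, $\delta=0$ exactly when the frame is orthonormal, in which case it is a regular simplex.

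**A bound for frames.** For $x$ in a frame, put $\sigma=\sum_{y\ne x}g_{xy}$ and $\beta=\sum_{y\ne x}(1-a_y)$, with sums over the frame. By (4), $1-a_y\ge g_{xy}a_x$, so $\beta\ge\sigma a_x$. Also $a_y\ge1-\beta$ for $y\ne x$, so $1-a_x\ge\sigma(1-\beta)$. Adding these and using $\delta=1-a_x+\beta$ gives
$$\sum_{y\ne x}g_{xy}\le\sigma_0:=\frac{\delta}{2-\delta}.\tag{5}$$

Now let $X$ be stationary of diameter less than $c_2$, with least inner product $-t$. Then $\delta<3-\sqrt5<1$. Equation (3) says that
$$v=u_x+\sum_y\frac{\omega_{xy}}{t\,d_x}\,u_y.$$
By Carathéodory's theorem, each $x$ lies in a frame $\{x\}\cup N_x$, where $N_x$ consists of tight neighbours of $x$. If all $u_x$ are mutually orthogonal, we are done.

Otherwise choose $x\ne x'$ maximizing $g=g_{xx'}\in(0,1)$. Then $x'\notin N_x$, and we can write
$$u_{x'}=g\,u_x+\sum_{y\in N_x}b_yu_y.\tag{6}$$
Let $B^+$ and $B^-$ be the sums of the positive and negative parts of the $b_y$. Pairing (6) with $v$ gives $B^+-B^-=1-g$. Pairing it with $u_{x'}$ and using the maximality of $g$ gives $1-g^2\le gB^+$. Hence
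$$\frac{B^-}{B^+}=1-\frac{1-g}{B^+}\ge\frac1{1+g}.\tag{7}$$

If $b_y<0$, pairing (6) with $u_y$ gives $-b_y\le\sum_{z:\,b_z>0}b_zg_{yz}$. Summing over such $y$ and using (5) gives
$$B^-\le\sigma_0B^+.\tag{8}$$

**The points $x,x'$ lie in a common frame.** (For $S^2$, compare [K1, Lemma 4.1].) For every $s$,
$$v=s\,u_{x'}+(1-sg)u_x+\sum_{y\in N_x}(a_y-sb_y)u_y.$$
Increase $s$ from $0$ until a coefficient first vanishes. By (4), this happens at some $s\le1$, so $1-sg>0$. The remaining vectors form a frame containing $x$ and $x'$. Thus $g\le\sigma_0$ by (5).

Together with (7) and (8), this gives $\sigma_0(1+\sigma_0)\ge1$. So $\sigma_0\ge(\sqrt5-1)/2$, and
$$\delta=\frac{2\sigma_0}{1+\sigma_0}\ge3-\sqrt5,$$
a contradiction. ∎

The first part of this proof also gives the equality case of Jung's theorem: a finite set of diameter at most $c_1$ whose convex hull contains $0$ contains a regular simplex. Indeed, take $t=1/(n+1)$, so that $\delta=0$. Then $v$ lies in the cone spanned by the $u_x$, and Carathéodory's theorem supplies a frame.

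### 5.3. Proof of Theorem C(1)

Put $c=c_1$. By Proposition 12 and Lemma 2(c), $\|Y^{\le c}\|\to\|Y^{<r}\|$ is an equivalence for $c_1<r\le c_2$. It remains to identify $\|Y^{\le c}\|$.

By Proposition 12 and Lemma 11, $K_p$ consists of the tuples whose set of entries is a regular simplex, and it is open and closed in $Y_p^{\le c}$.

Let $\mathcal F=SO(n+1)/A_{n+2}$ be the space of inscribed regular simplices, regarded as vertex sets. Put
$$E_p=\{(P,y):P\in\mathcal F,\ y\in P^{p+1}\},$$
and let $E_p^-$ be the part where $y$ omits a vertex of $P$. Then $E_p=E_p^-\sqcup K_p$ and $Y_p^{\le c}=Y_p^-\sqcup K_p$. So $\|Y^{\le c}\|$ is the homotopy pushout of
$$\|E\|\longleftarrow\|E^-\|\longrightarrow\|Y^-\|.$$

Consider the barycentre map $\mu(y,s)=\sum_as_ay_a$. By the equality case of Jung's theorem, it sends $\|Y^-\|$ to $\mathbb R^{n+1}\setminus0$. There are no singular values in $(0,c)$, so the inclusions
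$$S^n\to\|Y^{\le0}\|\to\|Y^{<c}\|\to\|Y^-\|$$
are equivalences. The first is one because $Y^{\le0}$ is the constant system $S^n$, and the others by Lemma 2. Their composite with $\mu$ is the standard inclusion. Hence $\mu:\|Y^-\|\to\mathbb R^{n+1}\setminus0$ is an equivalence.

The projections $\pi$ from $\|E\|$ and $\|E^-\|$ to $\mathcal F$ are fibre bundles. Their fibres are the realized models of a simplex and of its boundary. Therefore both
$$\pi:\|E\|\to\mathcal F\qquad\text{and}\qquad(\pi,\mu):\|E^-\|\to\mathcal F\times(\mathbb R^{n+1}\setminus0)$$
are equivalences.

The pushout diagram is thus equivalent to $\mathcal F\leftarrow\mathcal F\times S^n\to S^n$, whose homotopy pushout is $S^n*\mathcal F$. Whitehead's theorem completes the proof. ∎
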